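\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\title[Geometric control for discontinuous damping]{Geometric Control for Discontinuous Damping on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
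\begin{abstract}
We prove that a piecewise continuous damping with porous interfaces uniformly stabilizes the wave equation on a closed Riemannian manifold if and only if it satisfies the generalized geometric control condition of Burq and G\'erard. The same condition determines all times of observability. In particular, a finite union of Lipschitz domains or polyhedra observes waves in time $T$ exactly when geodesics of length $T$ spend a uniformly positive time in its closure. This settles the Burq--G\'erard conjecture for polyhedral dampings on tori of every dimension. We also obtain it for all dampings of bounded variation on closed surfaces. The proof uses a modulated weak limit along a geodesic selected by averaging, and unique continuation for the limit equation. The conjecture for arbitrary measurable dampings is not settled here.
\end{abstract}
\maketitle

\section{Introduction and main results}
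\subsection{Background}
Let $(M,g)$ be a smooth compact connected Riemannian manifold without boundary, of dimension $d\ge2$. A \emph{damping} is a function $0\le W\in L^\infty(M)$. The damped wave equation and its energy are
\begin{equation}\label{eq:wave}
 \partial_t^2u-\Delta u+W\partial_tu=0,\qquad
 E(u,t)=\frac12\int_M\bigl(|\nabla u|^2+|\partial_tu|^2\bigr)\dd x.
\end{equation}
\emph{Uniform stabilization} means that $E(u,t)\le Ce^{-ct}E(u,0)$ for all finite-energy solutions and all $t\ge0$, with fixed $C,c>0$. \emph{Observability in time $T$} means that finite-energy solutions of $\partial_t^2z=\Delta z$ satisfy
\begin{equation}\label{eq:obs}
 E(z,0)\le C\int_0^T\!\!\int_MW|\partial_tz|^2\dd x\dd t.
\end{equation}

For continuous $W$, both properties are decided by the geometric control condition, which requires geodesics to meet $\{W>0\}$ \cite{RT,BLR,BG97}. This criterion fails already for the indicator of a smooth domain $\omega$. Lebeau \cite{Lebeau} showed that an open hemisphere observes waves, although the equator misses it. The classical arguments give a sufficient condition involving the interior of $\omega$ and a necessary one involving its closure; see \cite{HPT}. They leave undecided the geodesics that run along $\partial\omega$.

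Burq and G\'erard \cite{BG} proposed a generalized condition: for some $T$, the means of $W$ over all sufficiently thin tubes around geodesics of length $T$ should have a positive lower bound. They proved that it is necessary for uniform stabilization, and conjectured that it is sufficient for every damping on every $M$. They established sufficiency for sums of indicators of polygons on a flat two-torus. Zhu \cite{Zhu} treated dampings of hemisphere type on spheres and Zoll surfaces of revolution, and Rouveyrol \cite{Rou} gave sufficient conditions for polyhedra on tori of higher dimension. Jaye and Sethi \cite{JS} recently studied rough damping on the two-torus through quantitative uniqueness. To our knowledge, no characterization was available for polyhedra in all dimensions, or for smooth domains in a general manifold. We obtain one for a class containing both.

The method comes from Deng's work \cite{Deng} on polynomial decay on the two-torus. There, a quasimode is modulated by one of its own frequencies. A nonzero weak limit survives and solves a simpler equation, and the damping then forces this limit to vanish. We apply that idea around a moving point of phase space, at the square root of the wavelength, which is the scale of the second microlocalization in \cite{BG}. The modulated functions form a wave packet transform in the sense of \cite{CF}. Since no single packet need carry a fixed share of the mass, we choose the center by averaging and normalize by the mass near it. This step is akin to Kovrijkine's choice of good intervals \cite{Kov}. For the limit equation we use holomorphic extension in time, as Burq and Zhu \cite{BZhu} did for measurable observation sets.

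\subsection{Notation and the main theorem}
Write $B(x,r)$ for a geodesic ball and $F_r(x)$ for the mean of a function $F$ over it. Set
\begin{equation}\label{eq:G}
 \cG_W(T)=\liminf_{r\to0}\ \inf_\gamma\int_0^TW_r(\gamma(t))\dd t,
\end{equation}
where $\gamma$ ranges over unit-speed geodesics. The condition of Burq and G\'erard is equivalent to $\cG_W(T)>0$ for some $T$; see Section~\ref{sec:balls}. The one-dimensional content of $N\subset M$ is
\[
 \cC(N)=\inf\Bigl\{\sum_ir_i:N\subset\bigcup_iB(x_i,r_i)\Bigr\}.
\]

We call $W$ \emph{tame} if, for each $\delta>0$, there are $c>0$ and Borel sets $N_r$, with $\cC(N_r)\to0$ as $r\to0$, such that the following holds for all small $r$ and all $x\in M$:
\begin{equation}\label{eq:tame}
 \begin{gathered}
 \text{if }(W\one_{M\setminus N_r})_r(x)\ge\delta,\text{ then }B(x,2r)\text{ contains a ball }B'\\
 \text{of radius }cr\text{ with }W\ge c\text{ almost everywhere on }B'\setminus N_r.
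 \end{gathered}
\end{equation}
For piecewise continuous dampings, the sets $N_r$ will be empty.

An open set $\omega$ has the \emph{corkscrew property} if, for some $\kappa>0$, the set $\omega\cap B(x,r)$ contains a ball of radius $\kappa r$ whenever $x\in\overline\omega$ and $r$ is small. Finite unions of Lipschitz domains have this property, and so do finite unions of open convex polyhedra in a flat torus. A closed set is \emph{porous} if, for some $\kappa>0$, every small ball $B(x,r)$ contains a ball of radius $\kappa r$ that misses the set. Finite unions of compact Lipschitz hypersurfaces are porous, as is the von Koch curve.

\begin{theorem}[Geometric characterization]\label{thm:main}
Let $W$ be a tame damping on $M$. Then:
\begin{enumerate}[label=(\roman*)]
\item For each $T>0$, observability in time $T$ holds if and only if $\cG_W(T)>0$.
\item Uniform stabilization holds if and only if $\cG_W(T)>0$ for some $T$.
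\item Every $W=\one_\omega$, with $\omega$ an open set having the corkscrew property, is tame. For this damping, $\cG_W(T)>0$ is equivalent to
\begin{equation}\label{eq:closure}
 \inf_\gamma\bigl|\{t\in[0,T]:\gamma(t)\in\overline\omega\}\bigr|>0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:classes}
The following dampings, and all finite sums of them, are tame:
\begin{enumerate}[label=(\alph*)]
\item $a\one_D$, where $a\ge0$ is continuous and $\partial D$ is porous;
\item every damping in $H^\sigma(M)$ with $\sigma>(d-1)/2$;
\item every damping of bounded variation, when $d=2$.
\end{enumerate}
\end{proposition}

No symmetry or analyticity of the metric is assumed. On the flat two-torus, polygons were settled in \cite{BG}, and we claim no priority over \cite{JS} for rough dampings on that torus. A general measurable damping need not be tame, so the theorem does not prove the full conjecture.

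\subsection{Outline of the proof}
There are six steps. Section~\ref{sec:reduction} formulates an estimate for narrow frequency windows and sets up a sequence contradicting it. Section~\ref{sec:modulation} introduces the modulated functions and computes their equation along a geodesic. Section~\ref{sec:limit} selects a geodesic that carries a nonzero limit, and shows that the limit vanishes on a fixed ball for a set of times of positive measure. Section~\ref{sec:unique} rules out such a limit. Section~\ref{sec:decay} sums the windows and deduces observability and energy decay. Section~\ref{sec:classes} verifies tameness for the stated classes.

\section{Reduction to frequency windows}\label{sec:reduction}
\subsection{Damped balls along geodesics}\label{sec:balls}
A unit-speed geodesic minimizes distance on intervals shorter than the injectivity radius. Hence
\begin{equation}\label{eq:visit}
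 m_r(x):=\bigl|\{t\in[0,T]:\gamma(t)\in B(x,r)\}\bigr|\le C_Tr.
\end{equation}
Let $\Gamma_r$ be the $r$-neighborhood of $\gamma([0,T])$. For small $r$, its volume is comparable to $r^{d-1}$, and
\[
 m_r\le C_Tr\one_{\Gamma_r},\qquad m_{2r}\ge r\one_{\Gamma_r}.
\]
By Fubini's theorem, the integral in \eqref{eq:G} is comparable to $r^{-d}\int_MWm_r$. Thus $\cG_W(T)>0$ exactly when the means of $W$ over the thin tubes $\Gamma_r$ have a positive lower bound.

Until the end of Section~\ref{sec:low}, we assume that $W$ is tame and $\cG_W(T)>0$. The function $\cG_W$ is Lipschitz because $W$ is bounded. We may therefore fix
\[
 0<T_0<T_1<T_2<T\qquad\text{with}\quad\cG_W(T_0)>0.
\]

\begin{lemma}\label{lem:goodtimes}
There are $c_0>0$ and Borel sets $N_r$, with $\cC(N_r)\to0$, for which
\[
 S_r=\{W\ge c_0\}\cup N_r
\]
has the following property when $r$ is small. For every unit-speed geodesic $\gamma$ and all $t$ in a subset of $[0,T_0]$ of measure at least $c_0$, the ball $B(\gamma(t),2r)$ contains a ball of radius $c_0r$ that lies in $S_r$ up to a null set.
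\end{lemma}
\begin{proof}
Define $\delta$ by $\cG_W(T_0)=4\delta T_0$, and take $c$ and $N_r$ from \eqref{eq:tame}. For any ball $B(x_i,r_i)$, estimate \eqref{eq:visit} gives
\[
 \int_0^{T_0}(\one_{B(x_i,r_i)})_r(\gamma(t))\dd t
 \le C\min\{1,(r_i/r)^d\}(r+r_i)\le 2Cr_i.
\]
Summing over a cover shows that $\int_0^{T_0}(\one_{N_r})_r(\gamma(t))\dd t\le 2C\cC(N_r)$. For small $r$, it follows that
\[
 \int_0^{T_0}(W\one_{M\setminus N_r})_r(\gamma(t))\dd t\ge2\delta T_0.
\]
The integrand is therefore at least $\delta$ on a set of measure at least $\delta T_0/\norm W_\infty$. At these times \eqref{eq:tame} applies.
\end{proof}

\subsection{Mass on sets of small content}
Let $\Lambda=\sqrt{-\Delta}$, and let $\mathcal E(s,K)$ be the span of its eigenfunctions with eigenvalue in $[s-K,s+K]$. The next lemma is needed only when the sets $N_r$ are nonempty.

\begin{lemma}\label{lem:content}
For each $K\ge1$ there is $C_K$ such that, for large $s$, all $u\in\mathcal E(s,K)$, and all Borel sets $N$,
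\[
 \int_N|u|^2\dd x\le C_K\,\cC(N)\norm u_2^2.
\]
\end{lemma}
\begin{proof}
It suffices to prove $\int_{B(x,r)}|u|^2\le C_Kr\norm u_2^2$ for all $r>0$. This is a standard bound of Sogge \cite{Sogge}, and we recall its proof for spectral clusters. With $h=1/s$, we have $\norm{(h^2\Delta+1)u}_2\le C_Kh\norm u_2$. A finite microlocal partition near the unit cosphere bundle splits $u$ into pieces $u^\alpha$, with an error $O(h^\infty)\norm u_2$ in $L^\infty$. Each piece is localized where $\partial_{\xi_1}|\xi|_g^2\ne0$ in suitable coordinates. There the equation factors into an evolution equation in $x_1$, whose energy estimate gives
\[
 \sup_{x_1}\norm{u^\alpha(x_1,\cdot)}_2\le C_K\norm u_2;
\]
see \cite[Section 7.4]{Zworski}. A ball of radius $r$ lies in a slab of width $Cr$, and integration in $x_1$ gives the bound.
\end{proof}

\subsection{The contradiction sequence}
The main estimate has a constant independent of the width of the window.

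\begin{proposition}\label{prop:window}
There is $C_0$ with the following property. For every $K\ge1$ there is $s_K$ such that, for $s\ge s_K$ and $u_0\in\mathcal E(s,K)$,
\begin{equation}\label{eq:window}
 \norm{u_0}_2^2\le C_0\int_0^{T_1}\!\!\int_MW|e^{-it\Lambda}u_0|^2\dd x\dd t.
\end{equation}
\end{proposition}

Suppose that this is false. For each $n$ there is then a width $K_n$ for which \eqref{eq:window} fails, with $C_0=n$, at arbitrarily large $s$. Choose such frequencies $s_n=1/h_n$ so large that
\[
 h_nK_n^2\to0,\qquad C_{K_n}\cC(N_{\sqrt{h_n}})\to0.
\]
Let $u_{0,n}$ be corresponding data of norm one. Dropping the index from $h_n$, define
\[
 u_n(t)=e^{-it(\Lambda-s_n)}u_{0,n},\qquad
 f_n=(2ih\partial_t+h^2\Delta+1)u_n,\qquad
 b_n=\one_{S_{\sqrt h}}u_n.
\]
The functions $u_n$ are smooth. Since $f_n=-(h\Lambda-1)^2u_n$, we have $\norm{f_n(t)}_2\le h^2K_n^2$. The failure of \eqref{eq:window} controls $u_n$ on $\{W\ge c_0\}$, and Lemma~\ref{lem:content} controls it on $N_{\sqrt h}$. Consequently,
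\begin{gather}
 \norm{u_n(t)}_2=1,\qquad \sup_t\norm{(h^2\Delta+1)u_n(t)}_2\to0,\label{eq:seq1}\\
 \varepsilon_n:=\frac1n+\int_0^{T_1}\bigl(h^{-2}\norm{f_n(t)}_2^2+\norm{b_n(t)}_2^2\bigr)\dd t\to0.\label{eq:seq2}
\end{gather}

\section{Modulation along geodesics}\label{sec:modulation}
\subsection{Two averaging identities}
Let $\Phi_t$ be the geodesic flow on $TM$. It preserves $|\xi|$ and the Liouville measure $\dd\rho=\dd x\dd\xi$. For $\rho=(x,\xi)\in TM$ and a bounded Borel function $v$ on $M$, set
\begin{equation}\label{eq:V}
 V_\rho v(y)=e^{-i\xi\cdot y/\sqrt h}\,v\bigl(\exp_x(\sqrt h\,y)\bigr),\qquad y\in T_xM.
\end{equation}
Write $\langle y\rangle=(1+|y|^2)^{1/2}$. Let $\mathcal H_*$ be the Hilbert space of distributions on $\R^d$ with finite norm
\[
 \norm U_*=\norm{\langle y\rangle^{-d}U}_{H^{-d}}.
\]
This norm is invariant under orthogonal maps, so it is defined on each tangent space. With $\ip U\psi=\int U\overline\psi\dd y$, we have
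\begin{equation}\label{eq:test}
 |\ip U\psi|\le\norm U_*\norm{\langle y\rangle^d\psi}_{H^d}.
\end{equation}
Fix a nonzero real radial function $\phi\in C_c^\infty(\R^d)$.

\begin{lemma}\label{lem:average}
There are positive constants $C_d$ and $c_\phi$ such that
\[
 \int_{TM}\norm{V_\rho v}_*^2\dd\rho=C_dh^{d/2}\norm v_2^2,\qquad
 \int_{TM}|\ip{V_\rho v}\phi|^2\dd\rho=c_\phi h^{d/2}\norm v_2^2.
\]
\end{lemma}
\begin{proof}
Fix $x$. The modulation in \eqref{eq:V} translates the Fourier transform by $\xi/\sqrt h$. By Plancherel's theorem and the integrability of $\langle\eta\rangle^{-2d}$, each integral in $\xi$ is a constant multiple of
\[
 h^{d/2}\int_{T_xM}k(y)\,\bigl|v(\exp_x(\sqrt h\,y))\bigr|^2\dd y.
\]
Here $k=\langle y\rangle^{-2d}$ in the first case and $k=\phi^2$ in the second. The point $\exp_x(\sqrt h\,y)$ is the base point of $\Phi_{\sqrt h}(x,y)$. Since $k$ is radial, invariance of Liouville measure shows that the integral of this expression over $x\in M$ is $h^{d/2}\norm v_2^2\int k$.
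\end{proof}

\subsection{The equation in a moving frame}
Let $\gamma$ be the geodesic with initial data $\rho$. A parallel orthonormal frame identifies each $T_{\gamma(t)}M$ with $\R^d$, and $\dot\gamma$ becomes a constant vector $p$. For a function $u(t,x)$, define
\[
 \cU_\rho u(t,y)=e^{-i(1+|p|^2)t/(2h)}\,V_{\Phi_t\rho}\bigl(u(t)\bigr)(y).
\]

\begin{lemma}\label{lem:frame}
On any compact set of $y$, for small $h$ and smooth $v,u$,
\begin{align}
 V_\rho(h^2\Delta+1)v&=\bigl(1-|p|^2+\sqrt h\,\mathcal A_1\bigr)V_\rho v,\label{eq:static}\\
 h^{-1}\cU_\rho(2ih\partial_t+h^2\Delta+1)u
 &=\bigl(2i\partial_t+\Delta_y-R(t)y\cdot y+\sqrt h\,\mathcal A_2\bigr)\cU_\rho u.\label{eq:moving}
\end{align}
The matrix $R(t)$ is real, symmetric, and independent of $h$. It depends continuously on $t$, $\rho$, and the initial frame. The $\mathcal A_j$ are differential operators in $y$ of order at most two. On the compact set, their coefficients and all $y$-derivatives of these are $O(1+|p|^2)$, uniformly in the other parameters.
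\end{lemma}
\begin{proof}
Put $\Psi(t,z)=\exp_{\gamma(t)}z$. In the normal coordinates $z$,
\[
 \Delta=g^{jk}\partial_j\partial_k+\beta^j\partial_j,\qquad
 g^{jk}=\delta^{jk}+g_2^{jk}(t,z)+O(|z|^3),\qquad \beta=O(|z|),
\]
where $g_2^{jk}$ is a quadratic form in $z$. If $\widetilde u(t,z)=u(t,\Psi(t,z))$, the chain rule gives
\[
 (\partial_tu)(t,\Psi)=\partial_t\widetilde u-X\cdot\nabla_z\widetilde u,\qquad
 X=(\mathrm d_z\Psi)^{-1}\partial_t\Psi.
\]
Along the geodesic $\tau\mapsto\Psi(t,\tau z)$, the vector $\partial_t\Psi(t,\tau z)$ is a Jacobi field. Its initial value is $p$, and its initial derivative is zero because the frame is parallel. In a radially parallel frame it thus equals $p+O(|p||z|^2)$ at $\tau=1$, while $\mathrm d_z\Psi=I+O(|z|^2)$. Therefore
\[
 X=p+X_2(t,z)+O(|p||z|^3),
\]
where $X_2$ is real, quadratic in $z$, and linear in $p$.

Now set $z=\sqrt h\,y$ and remove the factor $e^{ip\cdot z/h}$. The operator $h\nabla_z$ becomes $ip+\sqrt h\,\nabla_y$. Thus $h^2\Delta+1$ becomes
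\[
 1-|p|^2+2i\sqrt h\,p\cdot\nabla_y+h\Delta_y-h\,g_2^{jk}(t,y)p_jp_k+O(h^{3/2}),
\]
which proves \eqref{eq:static}. Likewise, $2ih\partial_t$ becomes
\[
 2ih\partial_t+2|p|^2-2i\sqrt h\,p\cdot\nabla_y+2h\,X_2(t,y)\cdot p+O(h^{3/2}).
\]
By Taylor's formula, both remainders are $h^{3/2}$ times operators of the stated type. In the sum, the terms of order $\sqrt h$ cancel, and the time phase in $\cU_\rho$ removes the constant $1+|p|^2$. This proves \eqref{eq:moving}, with $R(t)y\cdot y=g_2^{jk}(t,y)p_jp_k-2X_2(t,y)\cdot p$.
\end{proof}

\section{Selection of a geodesic and a nonzero limit}\label{sec:limit}
\subsection{Choice of the center}
Consider the compact flow-invariant shell
\[
 \cK=\{(x,\xi)\in TM:T_0/T_1\le|\xi|\le2\}.
\]
Outside $\cK$, the quantity $|1-|\xi|^2|$ is comparable to $1+|\xi|^2$. Pairing \eqref{eq:static} with $\phi$ and using \eqref{eq:test}, we obtain
\[
 |\ip{V_\rho v}\phi|\le C\norm{V_\rho(h^2\Delta+1)v}_*+C\sqrt h\norm{V_\rho v}_*,
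 \qquad\rho\notin\cK.
\]
Apply this to $v=u_n(t)$. Lemma~\ref{lem:average} and \eqref{eq:seq1} show that, for large $n$ and all $t$,
\begin{equation}\label{eq:shell}
 \int_\cK|\ip{V_\rho u_n(t)}\phi|^2\dd\rho\ge\tfrac12c_\phi h^{d/2}.
\end{equation}

For $\rho\in\cK$, define
\begin{align*}
 \mu_n(\rho)^2&=\int_0^{T_1}|\ip{\cU_\rho u_n(t)}\phi|^2\dd t,\\
 e_n(\rho)&=\int_0^{T_1}\Bigl(\norm{\cU_\rho u_n}_*^2
 +\varepsilon_n^{-1}h^{-2}\norm{\cU_\rho f_n}_*^2
 +\varepsilon_n^{-1}\norm{\cU_\rho b_n}_*^2\Bigr)\dd t.
\end{align*}
These quantities do not depend on the choice of frame. Flow invariance, \eqref{eq:shell}, Lemma~\ref{lem:average}, and \eqref{eq:seq2} give
\[
 \int_\cK\mu_n^2\dd\rho\ge\tfrac12c_\phi T_1h^{d/2},\qquad
 \int_\cK e_n\dd\rho\le C_d(T_1+1)h^{d/2}.
\]
Hence there are a constant $C_1$ and points $\rho_n\in\cK$ with
\[
 e_n(\rho_n)<C_1\mu_n(\rho_n)^2.
\]
In particular, $\mu_n(\rho_n)>0$. Choose a parallel frame along the geodesic $\gamma_n$ issued from $\rho_n$, and set
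\[
 (w_n,F_n,G_n)=\mu_n(\rho_n)^{-1}\bigl(\cU_{\rho_n}u_n,\ h^{-1}\cU_{\rho_n}f_n,\ \cU_{\rho_n}b_n\bigr).
\]
Then
\begin{equation}\label{eq:normalized}
 \begin{gathered}
 \int_0^{T_1}|\ip{w_n}\phi|^2\dd t=1,\qquad \int_0^{T_1}\norm{w_n}_*^2\dd t\le C_1,\\
 \int_0^{T_1}\bigl(\norm{F_n}_*^2+\norm{G_n}_*^2\bigr)\dd t\le C_1\varepsilon_n\to0.
 \end{gathered}
\end{equation}
The normalizing factor may be arbitrarily large. The choice of $\rho_n$ ensures that both errors remain small after multiplication by it.

\subsection{The limit equation}
Pass to a subsequence along which $\rho_n$ and the initial frames converge. The matrices $R_n$ of Lemma~\ref{lem:frame} then converge uniformly on $[0,T_1]$ to a continuous matrix $R$. We may also assume that $w_n\rightharpoonup w$ in $L^2(0,T_1;\mathcal H_*)$.

For $\psi\in C_c^\infty(\R^d)$ and large $n$, equation \eqref{eq:moving} gives
\[
 2i\frac{\mathrm d}{\mathrm dt}\ip{w_n}\psi
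 =\ip{F_n}\psi-\ip{w_n}{(\Delta_y-R_ny\cdot y+\sqrt h\,\mathcal A_2^*)\psi}.
\]
By \eqref{eq:test} and \eqref{eq:normalized}, the right-hand side is bounded in $L^2(0,T_1)$. Passing to the limit yields
\begin{equation}\label{eq:limit}
 2i\partial_tw+\Delta_yw-(R(t)y\cdot y)\,w=0.
\end{equation}
This equation places $\partial_tw$ in $L^2$ with values in a polynomially weighted Sobolev space of negative order. Thus $w$ has a representative in $C([0,T_1];\mathcal S'(\R^d))$.

Moreover, $\ip{w_n}\psi$ is bounded in $H^1(0,T_1)$. Compactness of the embedding into $C([0,T_1])$ gives
\begin{equation}\label{eq:uniform}
 \ip{w_n(t)}\psi\longrightarrow\ip{w(t)}\psi\quad\text{uniformly on }[0,T_1].
\end{equation}
Taking $\psi=\phi$ in \eqref{eq:uniform} and using \eqref{eq:normalized}, we find that
\begin{equation}\label{eq:nonzero}
 \int_0^{T_1}|\ip w\phi|^2\dd t=1.
\end{equation}

\subsection{The damping constraint on the limit}
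\begin{lemma}\label{lem:vanish}
There is an open ball $B\subset\R^d$ such that $J=\{t:w(t)=0\text{ on }B\}$ has positive measure.
\end{lemma}
\begin{proof}
The speed of $\gamma_n$ lies in $[T_0/T_1,2]$, so it travels a distance of at least $T_0$ during $[0,T_1]$. Apply Lemma~\ref{lem:goodtimes} with $r=\sqrt h$. For a set of times of measure at least $c_0/2$, some Euclidean ball of radius $c_0/2$ in $\{|y|<2\}$ is mapped into $S_{\sqrt h}$, up to a null set, by $y\mapsto\exp_{\gamma_n(t)}(\sqrt h\,y)$.

There is a finite family of smaller balls such that every ball of radius $c_0/2$ in $\{|y|<2\}$ contains one of them. Along a subsequence, we therefore obtain a fixed ball $B$, a constant $c_1>0$, and measurable sets $J_n$ with
\[
 |J_n|\ge c_1,\qquad w_n(t)=G_n(t)\text{ on }B\quad\text{for }t\in J_n.
\]
For $\psi\in C_c^\infty(B)$, estimate \eqref{eq:normalized} gives $\int_{J_n}|\ip{w_n}\psi|^2\dd t\to0$. After a further extraction, $\one_{J_n}$ converges weak-$*$ in $L^\infty$ to a function $0\le\beta\le1$ with $\int\beta\ge c_1$. By \eqref{eq:uniform},
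\[
 \int_0^{T_1}\beta(t)\,|\ip{w(t)}\psi|^2\dd t=0.
\]
Using a countable dense family of test functions, we conclude that $\beta=0$ almost everywhere outside the closed set $J$. Hence $|J|\ge c_1$.
\end{proof}

\section{Unique continuation and the window estimate}\label{sec:unique}
\subsection{Uniqueness from a measurable set of times}
The matrix $R(t)$ need not be analytic, and $J$ need not contain an interval. Holmgren's theorem therefore does not apply to \eqref{eq:limit}.

\begin{proposition}\label{prop:unique}
Let $R(t)$ be continuous, real, and symmetric, and let $w\in C([0,T_1];\mathcal S'(\R^d))$ solve \eqref{eq:limit}. If $w(t)$ vanishes on a fixed open ball for all $t$ in a set $J$ of positive measure, then $w=0$.
\end{proposition}
\begin{proof}
Translate time so that $0\in J$ is a density point of $J$ in the interior of the time interval. We first remove the potential by a lens transform, as in \cite{Niederer}. Solve
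\[
 Y''+RY=0,\qquad Y(0)=I,\quad Y'(0)=0.
\]
For small $|t|$, the matrix $Y$ is invertible. The matrix $P=Y'Y^{-1}$ is symmetric and satisfies $P'+P^2+R=0$. Define $v$ by
\[
 w(t,y)=(\det Y)^{-1/2}e^{iPy\cdot y/2}\,v(t,Y^{-1}y).
\]
Substitution in \eqref{eq:limit} gives $2i\partial_tv+(Y^{-1}Y^{-T}\nabla)\cdot\nabla v=0$. In Fourier variables,
\begin{equation}\label{eq:free}
 \widehat v(t,\eta)=e^{-iQ(t)\eta\cdot\eta/2}\,\widehat v_0(\eta),\qquad
 Q(t)=\int_0^tY^{-1}Y^{-T}\dd\tau,
\end{equation}
where $v_0=w(0)$. Choose $C_2>0$ with $\norm{Q(t)-tI}\le C_2t^2$ for small $|t|$. Since $Y(0)=I$, there is a ball $B(y_0,2a)$ on which $v(t)$ vanishes for all small $t\in J$.

Fix $y\in B(y_0,a)$ and consider
\[
 H(\lambda)=(e^{\lambda\Delta/2}v_0)(y),\qquad\operatorname{Re}\lambda>0.
\]
This function is holomorphic. Since $v_0$ is tempered, there is an integer $m$ such that
\begin{equation}\label{eq:growth}
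 |H(\lambda)|\le C\epsilon^{-m}|1+\lambda|^m,
 \qquad\operatorname{Re}\lambda\ge\epsilon,\quad0<\epsilon<1.
\end{equation}

Let $\delta$ be small, put $\epsilon=C_2\delta^2$, and take $t\in J\cap[-\delta,\delta]$. By \eqref{eq:free}, the number $H(\epsilon+it)$ is the value at $y$ of the convolution of $v(t)$ with
\[
 k(z)=(2\pi)^{-d/2}(\det\Theta)^{-1/2}e^{-\Theta^{-1}z\cdot z/2},\qquad
 \Theta=\epsilon I+i(tI-Q(t)).
\]
The real symmetric matrix $tI-Q(t)$ has norm at most $\epsilon$. Diagonalizing it shows that
\[
 |\det\Theta|\ge\epsilon^d,\qquad\norm{\Theta^{-1}}\le\epsilon^{-1},\qquad
 \operatorname{Re}\Theta^{-1}\ge(2\epsilon)^{-1}I.
\]
The distributions $v(t)$ are bounded in $\mathcal S'$ and vanish on $B(y,a)$. We may thus multiply $k$ by a fixed smooth cutoff that is zero on $\{|z|\le a/2\}$ and one on $\{|z|\ge3a/4\}$. Each Schwartz seminorm of the product is $O(e^{-c/\epsilon})$. Therefore
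\begin{equation}\label{eq:small}
 |H(\epsilon+it)|\le Ce^{-c/\epsilon},\qquad t\in J\cap[-\delta,\delta].
\end{equation}

The function $\widetilde H(\lambda)=(1+\lambda)^{-m}H(\lambda)$ is bounded on $\{\operatorname{Re}\lambda\ge\epsilon\}$. For small $\delta$, we have $|J\cap[-\delta,\delta]|\ge\delta$. The Poisson--Jensen inequality, together with \eqref{eq:growth} and \eqref{eq:small}, gives
\[
 \log|\widetilde H(1+\epsilon)|
 \le\frac1\pi\int_\R\frac{\log|\widetilde H(\epsilon+it)|}{1+t^2}\dd t
 \le C\log\frac1\epsilon-\frac{c\delta}\epsilon.
\]
Since $\epsilon=C_2\delta^2$, the right-hand side tends to $-\infty$ as $\delta\to0$. Hence $H(1)=0$.

We have shown that the real-analytic function $e^{\Delta/2}v_0$ vanishes on $B(y_0,a)$. It vanishes identically, and so $w(0)=v_0=0$. The representation \eqref{eq:free} is available near any initial time. It shows that the closed set $\{t:w(t)=0\}$ is also open, which proves $w=0$.
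\end{proof}

\subsection{Proof of the window estimate}
Lemma~\ref{lem:vanish} and Proposition~\ref{prop:unique} force $w=0$. This is incompatible with \eqref{eq:nonzero}, and Proposition~\ref{prop:window} follows.

\section{Observability and energy decay}\label{sec:decay}
\subsection{Summation of the windows}
Let $z$ be a free wave and put $v=\partial_tz$. Expand
\[
 v(t)=\sum_\lambda e^{i\lambda t}v_\lambda,\qquad\Lambda v_\lambda=|\lambda|v_\lambda,\qquad
 \cN(v)^2=\sum_\lambda\norm{v_\lambda}_2^2,
\]
where $\lambda$ ranges over the real numbers for which $|\lambda|$ is an eigenvalue of $\Lambda$. Then $E(z,0)\le\cN(v)^2\le2E(z,0)$.

\begin{lemma}\label{lem:high}
There are $\lambda_0$ and $C$ such that
\begin{equation}\label{eq:high}
 \cN(v)^2\le C\int_0^{T_2}\!\!\int_MW|v|^2\dd x\dd t+C\sum_{|\lambda|\le\lambda_0}\norm{v_\lambda}_2^2.
\end{equation}
\end{lemma}
\begin{proof}
Choose a real $\theta\in C_c^\infty((-1,1))$ with $\sum_{j\in\Z}\theta(\tau-j)^2=1$. Set
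\[
 \theta_j(\tau)=\theta(\tau/K-j),\qquad v^j=\theta_j(D_t)v,\qquad D_t=-i\partial_t.
\]
Let $\psi\in C_c^\infty((0,T_2))$ take values in $[0,1]$ and equal one on an interval of length $T_1$. Proposition~\ref{prop:window} is invariant under time translation and complex conjugation. Thus, for $|j|$ above a threshold $j_K$,
\[
 \cN(v^j)^2\le C_0\norm{\psi W^{1/2}v^j}_{L^2(\R\times M)}^2.
\]

Write $\psi v^j=\theta_j(D_t)(\psi v)+r^j$. The Fourier transform of $r^j$ in time is
\[
 \sum_\lambda\widehat\psi(\tau-\lambda)\bigl(\theta_j(\lambda)-\theta_j(\tau)\bigr)v_\lambda.
\]
The functions $v_\lambda$ with different values of $|\lambda|$ are orthogonal, and
\[
 \sum_j|\theta_j(\lambda)-\theta_j(\tau)|^2\le CK^{-2}|\lambda-\tau|^2.
\]
It follows that $\sum_j\norm{r^j}_{L^2(\R\times M)}^2\le CK^{-2}\cN(v)^2$. Since $W$ commutes with $\theta_j(D_t)$, summation over $j$ gives
\[
 \cN(v)^2\le2C_0\norm{\psi W^{1/2}v}_{L^2(\R\times M)}^2+CK^{-2}\cN(v)^2
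 +\sum_{|\lambda|\le K(j_K+1)}\norm{v_\lambda}_2^2.
\]
The constants $C_0$ and $C$ do not depend on $K$. For large $K$, the middle term can be absorbed.
\end{proof}

\subsection{Removal of the low frequencies}\label{sec:low}
We use compactness and uniqueness, as in \cite{BLR}. If \eqref{eq:obs} fails, there is a sequence with $\cN(v)=1$ whose observations on $(0,T)$ tend to zero. The last sum in \eqref{eq:high} involves a finite-dimensional space. A weak limit of the sequence is therefore a nonzero $v$ with $W^{1/2}v=0$ on $(0,T)\times M$.

Let $\Pi$ be the monic polynomial whose roots are the frequencies $\lambda$ with $|\lambda|\le\lambda_0$. For $\chi\in C_c^\infty((0,T-T_2))$, set
\[
 \widetilde v(t)=\int\bigl(\Pi(-D_\tau)\chi\bigr)(\tau)\,v(t+\tau)\dd\tau.
\]
Its coefficients are $\Pi(\lambda)\widehat\chi(-\lambda)v_\lambda$. It has no low frequencies, and $W^{1/2}\widetilde v=0$ on $(0,T_2)\times M$. By \eqref{eq:high}, it is zero. Since $\chi$ is arbitrary, $v_\lambda=0$ for $|\lambda|>\lambda_0$.

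Thus $v$ is a finite exponential sum, and linear independence gives $W^{1/2}v_\lambda=0$ for each $\lambda$. The set $\{W>0\}$ has positive measure. At its density points, the eigenfunction $v_\lambda$ vanishes to infinite order. Aronszajn's strong unique continuation theorem \cite{Aronszajn} gives $v_\lambda=0$, a contradiction. This proves sufficiency in Theorem~\ref{thm:main}(i).

\subsection{Necessity of the geometric condition}
This direction holds for every damping and is essentially contained in \cite{BG}. We give the argument in order to keep the same time $T$. Ralston's Gaussian beam construction \cite{Ralston} provides, for each unit-speed geodesic $\gamma$ and small $h$, a smooth function $z_h$ on $[0,T]\times M$ with
\begin{gather*}
 E(z_h,0)\ge c,\qquad\norm{(\partial_t^2-\Delta)z_h}_{L^2([0,T]\times M)}\le C\sqrt h,\\
 |\partial_tz_h(t,x)|^2\le Ch^{-d/2}e^{-c\operatorname{dist}(x,\gamma(t))^2/h}.
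\end{gather*}
The constants are uniform in $\gamma$, since the phase and amplitude are determined by ordinary differential equations whose initial data range over a compact set.

Apply \eqref{eq:obs} to the free wave with the same initial data as $z_h$. The two functions differ by $O(\sqrt h)$ in energy norm. Splitting the spatial integral at distance $L\sqrt h$ from $\gamma(t)$ gives
\[
 c\le CL^d\int_0^TW_{L\sqrt h}(\gamma(t))\dd t+Ce^{-cL^2/2}+Ch.
\]
Fix $L$ large and let $h\to0$. We obtain $\cG_W(T)>0$, which completes part (i).

\subsection{Uniform stabilization}
Part (ii) follows from part (i) by Haraux's comparison argument \cite{Haraux}. Let $u$ solve \eqref{eq:wave}, let $z$ be the free wave with the same data, and put $e=u-z$. Then
\[
 (\partial_t^2-\Delta)e=-W\partial_tu,\qquad
 (\partial_t^2-\Delta+W\partial_t)e=-W\partial_tz.
\]
The energy estimates for these two equations give, with norms in $L^2((0,T)\times M)$,
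\[
 \norm{W^{1/2}\partial_tz}\le C_T\norm{W^{1/2}\partial_tu},\qquad
 \norm{W^{1/2}\partial_tu}\le2\norm{W^{1/2}\partial_tz}.
\]
Also, $\norm{W^{1/2}\partial_tu}^2=E(u,0)-E(u,T)$. Hence \eqref{eq:obs} is equivalent to the existence of $q<1$ with $E(u,T)\le qE(u,0)$ for all solutions. By iteration, this holds for some $T$ if and only if the energy decays exponentially.

\section{Tame dampings and completion of the main theorem}\label{sec:classes}
Two stability properties follow directly from \eqref{eq:tame}. The sum of two tame dampings is tame: apply the definition to each with $\delta/2$, and take the union of the exceptional sets. The product of a tame damping and a continuous $a\ge0$ is also tame. Indeed, if the mean of the product on a small ball $B(x,r)$ is at least $\delta$, uniform continuity bounds $a$ from below on $B(x,2r)$. In cases (b) and (c) of Proposition~\ref{prop:classes}, a smooth partition of unity lets us assume that $W$ has compact support in one chart.

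\subsection{Porous interfaces}
For case (a), it suffices to treat $\one_D$. We take $N_r=\emptyset$. Suppose that $(\one_D)_r(x)\ge\delta$, and use normal coordinates at $x$. By porosity, there is a fixed integer $m\ge2$ such that, whenever a small cube is divided into $m^d$ equal subcubes, one of them misses $\partial D$.

Start with the cube of side $2r$ containing $B(x,r)$, and subdivide $j$ times. The cubes that still meet $\partial D$ occupy a proportion at most $(1-m^{-d})^j$ of the volume. Choose $j$, depending on $\delta$, so large that they cannot cover $D\cap B(x,r)$ and that every cube of generation $j$ has diameter less than $r$. Some cube of this generation then meets $D\cap B(x,r)$ and misses $\partial D$. Being connected, it lies in $D\cap B(x,2r)$. This proves \eqref{eq:tame}.

\subsection{Sobolev dampings}
Let $W=\sum_{j\ge0}P_jW$ be a Littlewood--Paley decomposition in the chart, and choose $\epsilon>0$ with $2\sigma-2\epsilon>d-1$. Summing over the dyadic cubes $Q$ of side $2^{-j}$, the local Bernstein inequality gives
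\[
 \sum_Q\sup_Q|P_jW|^2\le C2^{jd}\norm{P_jW}_2^2\le C2^{j(d-2\sigma)}.
\]
Let $N^k$ be the union, over $j>k$, of those cubes of side $2^{-j}$ that meet a fixed compact neighborhood of the support of $W$ and satisfy $\sup_Q|P_jW|>2^{-j\epsilon}$. Then
\[
 \cC(N^k)\le C\sum_{j>k}2^{j(d-1-2\sigma+2\epsilon)}\longrightarrow0.
\]
Almost everywhere in that neighborhood outside $N^k$, the function $W$ is within $C2^{-k\epsilon}$ of the uniformly continuous function $\sum_{j\le k}P_jW$.

Put $N_r=N^{k(r)}$, where $k(r)\to\infty$ sufficiently slowly. The essential oscillation of $W$ on $B(x,r)\setminus N_r$ then tends to zero uniformly in $x$. For small $r$, the hypothesis of \eqref{eq:tame} implies $W\ge\delta/2$ almost everywhere on this set. This proves case (b).

\subsection{Bounded variation on surfaces}
We use three standard results from \cite[Chapter 3]{AFP}. Almost every superlevel set of a function of bounded variation has finite perimeter. The perimeter measure $\mu$ of a planar set $D$ has one-dimensional density one at $\mu$-almost every point. Finally, every square $Q$ satisfies
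\begin{equation}\label{eq:isoperimetric}
 \min\{|Q\cap D|,|Q\setminus D|\}\le C\mu(Q)^2.
\end{equation}
Given $\delta$, choose $D=\{W>\lambda\}$ of finite perimeter, with $\delta/4<\lambda<\delta/2$.

Divide the plane of the chart into half-open squares of side $\ell=\epsilon r$, where $\epsilon$ will depend only on $\delta$, $\norm W_\infty$, and the chart. Call $Q$ \emph{quiet} if $\mu(3Q)\le\epsilon_0\ell$. Here $0<\epsilon_0<1$ is a small absolute constant. By the density theorem, $\mu$-almost every point lies outside the quiet squares once $r$ is small enough. Therefore
\[
 \sum_{Q\text{ quiet}}\mu(Q)\longrightarrow0\qquad(r\to0).
\]

If $\epsilon_0$ is small, \eqref{eq:isoperimetric} shows that, in each quiet square, one of $Q\cap D$ and $Q\setminus D$ has area at most $|Q|/8$. Denote that set by $A_Q$. The maximal dyadic subsquares $Q'$ in which $A_Q$ has density greater than $1/8$ cover $A_Q$ up to a null set. By maximality, this density is at most $1/2$. Hence \eqref{eq:isoperimetric} bounds the side of $Q'$ by $C\mu(Q')$. The union $N_r'$ of all these subsquares thus satisfies $\cC(N_r')\to0$.

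Next, let $N_r''$ be the union of the balls $B(x,r)$ for which $\mu(B(x,2r))>Lr$, where $L$ is a large constant depending on the chart. Take a maximal disjoint family of the corresponding balls $B(x_i,2r)$. The balls $B(x_i,5r)$ cover $N_r''$, so
\[
 \cC(N_r'')\le\frac5L\,\mu\bigl(\{y:\mu(B(y,4r))>Lr\}\bigr)\longrightarrow0,
\]
again by the density theorem. Set $N_r=N_r'\cup N_r''$.

Suppose now that $(W\one_{M\setminus N_r})_r(x)\ge\delta$. Then $B(x,r)$ is not contained in $N_r''$, and so $\mu(B(x,2r))\le Lr$. Moreover, $D\setminus N_r$ has area at least $c_\delta r^2$ in $B(x,r)$. For small $\epsilon$, every square meeting $B(x,r)$ satisfies $3Q\subset B(x,2r)$. At most $9Lr/(\epsilon_0\ell)$ of these squares are not quiet, and their total area is at most $CL\epsilon r^2/\epsilon_0$. Fix $\epsilon$ so that this is less than $c_\delta r^2$.

Some quiet square $Q\subset B(x,2r)$ then meets $D\setminus N_r$ in a set of positive measure. Since $A_Q\subset N_r$ up to a null set, we must have $A_Q=Q\setminus D$. Thus $W>\delta/4$ almost everywhere on $Q\setminus N_r$. This proves case (c) and completes Proposition~\ref{prop:classes}.

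\subsection{Corkscrew sets}
Let $W=\one_\omega$, where $\omega$ has the corkscrew property. If $W_r(x)>0$, choose $x'\in\omega\cap B(x,r)$. The set $\omega\cap B(x',r)\subset B(x,2r)$ contains a ball of radius $\kappa r$, so $W$ is tame.

Denote the left-hand side of \eqref{eq:closure} by $\ell_\omega(T)$. For small $r$, the corkscrew property gives $W_r\ge c$ on $\overline\omega$, and therefore $\cG_W(T)\ge c\,\ell_\omega(T)$. In the other direction, $W_r\le1$ everywhere and $W_r\to0$ pointwise outside $\overline\omega$. Dominated convergence along each fixed geodesic gives $\cG_W(T)\le\ell_\omega(T)$. This proves part (iii) and finishes the proof of Theorem~\ref{thm:main}.

\end{document}
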